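\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{sat}{Theorem}[section]
\newtheorem{lem}[sat]{Lemma}
\newtheorem{prop}[sat]{Proposition}
\newtheorem{fact}[sat]{Fact}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\numberwithin{equation}{section}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BF}{\mathbb F}
\newcommand{\D}{\partial}
\newcommand{\normal}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\prank}{prank}
\DeclareM\relax
\end{document}

**Correction:** the preamble above was cut off; the complete paper follows.

```latex
\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{sat}{Theorem}[section]
\newtheorem{lem}[sat]{Lemma}
\newtheorem{prop}[sat]{Proposition}
\newtheorem{fact}[sat]{Fact}
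\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\numberwithin{equation}{section}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BF}{\mathbb F}
\newcommand{\D}{\partial}
\newcommand{\normal}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\prank}{prank}
\DeclareMathOperator{\length}{length}

\begin{document}

\title{A rank gap for hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed hyperbolic 3-manifolds whose fundamental groups need $5n$ generators, although each of their finite quotients is generated by $4n$ elements. The rank of a hyperbolic 3-manifold group can therefore exceed that of its profinite completion by any amount. We also show that the two ranks differ for some finite cover of every closed hyperbolic 3-manifold.

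\medskip
\noindent{\sc Mathematics Subject Classification:} 57K32, 20E18, 20F05
\end{abstract}

\maketitle

\section{Introduction}

The usual way to show that a group needs many generators is to find a finite quotient that does. Write $\rank(G)$ for the least number of generators of a group $G$. Its \emph{profinite rank} $\prank(G)$ is the largest rank of a finite quotient, or equivalently the least number of topological generators of the profinite completion. Clearly $\prank(G)\le\rank(G)$. For polycyclic groups the difference is at most one \cite{LW}, while for metabelian groups it can be arbitrarily large \cite{Noskov}. Free products give further examples, since Grushko's theorem fails for profinite groups \cite{Lucchini}.

Hyperbolic 3-manifold groups have an abundance of finite quotients: by work of Agol \cite{Agol} they are large and subgroup separable. One is led to ask whether
$$\prank(\pi_1M)=\rank(\pi_1M)$$
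for every hyperbolic 3-manifold $M$ of finite volume; see the questions that close Reid's ICM address \cite{Reid}. To our knowledge, no counterexample has been given. We prove:

\begin{sat}\label{thm:main}
For every $n\ge1$ there is a closed orientable hyperbolic 3-manifold $M$ such that $\rank(\pi_1M)=5n$, but every finite quotient of $\pi_1M$ is generated by $4n$ elements.
\end{sat}

Three comments may help to place this result. First, the $4n$ generators have to be chosen anew for each quotient. By subgroup separability, a finite subset of $\pi_1M$ that generates every finite quotient already generates $\pi_1M$. Second, our manifolds have Heegaard genus $5n$, so the phenomenon is different from the gap between rank and genus found by Li \cite{Li}. Finally, we do not produce two manifolds with the same finite quotients and different ranks, and we do not know whether the \emph{ratio} of $\rank$ to $\prank$ can be arbitrarily large.

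To prove Theorem \ref{thm:main} one needs a lower bound for rank that makes no use of finite quotients. Ours comes from the method that Biringer and Souto use in their finiteness theorem \cite{BS}, building on White \cite{White}. They represent a generating set by a \emph{carrier graph} of least length. The rank bounds the number of edges, and minimality then forces the geometry to be concentrated in short subgraphs.

This idea enters twice. It is behind the theorem of Souto \cite{Souto} and Biringer \cite{Biringer} that a long, thick surface bundle of genus $g$ has rank $2g+1$. We show that two of the relations of such a bundle can already force every finite quotient to be generated by $2g$ elements. A connected sum of $n$ bundles of genus two then has a gap of at least $n$. We make it hyperbolic by a Dehn surgery that leaves those two relations in each summand intact. The remaining difficulty is to see that the surgery does not lower the rank. For this we run the carrier graph argument in a free product, where it shows that killing a suitable high power of an element preserves rank (Proposition \ref{prop:power}).

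\medskip

For fibered manifolds we can say exactly when finite quotients detect the rank $2g+1$. Together with virtual fibering, this shows that the gap occurs in every commensurability class.

\begin{sat}\label{thm:covers}
Every closed hyperbolic 3-manifold has infinitely many finite covers $M$ with $\prank(\pi_1M)<\rank(\pi_1M)$.
\end{sat}

The paper is organized as follows. Section \ref{sec:finite} records a counting criterion that bounds profinite rank, and Section \ref{sec:surface} applies it to HNN extensions of surface groups. Carrier graphs are the subject of Section \ref{sec:graphs}. We prove Theorem \ref{thm:main} in Section \ref{sec:main} and Theorem \ref{thm:covers} in Section \ref{sec:fibered}. The lemma that makes our examples hyperbolic is deferred to an appendix.

\section{Generating finite quotients}\label{sec:finite}

Let $N$ be a normal subgroup of a finite group $L$. A \emph{lift} of a homomorphism $G\to L/N$ is a homomorphism $G\to L$ that projects to it. If $N$ is abelian and a lift exists, then the lifts are in bijection with the group of cocycles $Z^1(G,N)$.

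We need two results that rest on the classification of finite simple groups.

\begin{sat}\label{thm:half}
Suppose that the finite group $L$ has a unique minimal normal subgroup $N$, and that $N$ is nonabelian. If $k\ge2$ and $x_1,\dots,x_k\in L$ generate $L/N$, then at least half of the $|N|^k$ tuples $(n_1x_1,\dots,n_kx_k)$ with $n_i\in N$ generate $L$.
\end{sat}

Here, $\rank(L)\le k$ by Lucchini and Menegazzo \cite{LM}, the proportion is independent of the $x_i$ by Gasch\"utz \cite{Gaschutz}, and the bound is due to Detomi and Lucchini \cite{DL}.

\begin{sat}[Fulman--Guralnick \cite{FG}]
A nonabelian finite simple group $S$ has at most $|S|^{0.41}$ conjugacy classes.
\end{sat}

A nonabelian minimal normal subgroup $N$ is a direct product of such groups. So the number $c(N)$ of its conjugacy classes satisfies
\begin{equation}\label{eq:classes}
\frac{c(N)^2}{|N|}\le|N|^{-0.18}\le60^{-0.18}<\frac12 .
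\end{equation}

The next criterion is a form of the theory of crowns of Gasch\"utz and of Dalla Volta and Lucchini \cite{DVL}. The version we need has a short proof, which we include.

\begin{prop}\label{prop:criterion}
Let $G$ be a finitely generated group and let $k\ge2$. Assume that
\begin{enumerate}
\item $|Z^1(G,V)|\le|V|^k$ for every finite simple $G$-module $V$, and
\item for all $L$ and $N$ as in Theorem \ref{thm:half}, every homomorphism $G\to L/N$ has fewer than $\frac12|N|^k$ lifts.
\end{enumerate}
Then $\prank(G)\le k$.
\end{prop}

\begin{proof}
If not, let $Q$ be a smallest finite quotient of $G$ with $\rank(Q)>k$. Let $N$ be a minimal normal subgroup of $Q$, and choose $x_1,\dots,x_k\in Q$ that generate $Q/N$. For $\nu=(n_1,\dots,n_k)\in N^k$, the subgroup $H_\nu=\langle n_1x_1,\dots,n_kx_k\rangle$ is proper and satisfies $H_\nu N=Q$. Whenever $H_\nu\cap N$ is normal in $Q$ it must be trivial, and then we get a homomorphism
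$$s_\nu:Q\to Q/N\cong H_\nu\subset Q,\qquad s_\nu(x_i)=n_ix_i .$$

Suppose that $N$ is abelian. Then $H_\nu\cap N$ is normalized by both $H_\nu$ and $N$, so $s_\nu$ is defined for every $\nu$. These maps give $|N|^k$ distinct lifts of $G\to Q/N$, none of them surjective. The quotient map $G\to Q$ is one more lift, contradicting (1).

Suppose that $N$ is nonabelian. Let $Z$ be its centralizer in $Q$ and set $L=Q/Z$. Then $N$ embeds in $L$ as the unique minimal normal subgroup. By Theorem \ref{thm:half}, we have $H_\nu Z=Q$ for at least half of all $\nu$. For these, $H_\nu\cap N$ is normalized by $H_\nu$ and centralized by $Z$, so $s_\nu$ is defined. The compositions of the $s_\nu$ with $Q\to L$ give at least $\frac12|N|^k$ distinct lifts of $G\to L/N$, contradicting (2).
\end{proof}

\section{Surface groups with one stable letter}\label{sec:surface}

Let $\Sigma$ be a closed orientable surface of genus $g\ge2$, so that
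$$\pi_1\Sigma=\langle a_1,b_1,\dots,a_g,b_g\mid R\rangle,\qquad R=\prod_{i=1}^g a_ib_ia_i^{-1}b_i^{-1}.$$
For nontrivial $w\in\pi_1\Sigma$ we consider the group
$$\Lambda_w=\langle\,\pi_1\Sigma,\ t\mid ta_1t^{-1}=w\,\rangle .$$
It has $2g+1$ generators and two relations. The fundamental group of any $\Sigma$-bundle over the circle is a quotient of some $\Lambda_w$.

\begin{lem}\label{lem:nonabelian}
Every quotient of $\Lambda_w$ satisfies condition (2) of Proposition \ref{prop:criterion} with $k=2g$.
\end{lem}

\begin{proof}
It is enough to treat $\Lambda_w$ itself. A lift $f$ sends each generator into a prescribed coset of $N$. Choose the images of all generators except $b_g$ and $t$. The relation $R=1$ now prescribes the conjugate of $f(a_g)$ by $f(b_g)$, which leaves at most $|C_N(f(a_g))|$ choices for $f(b_g)$. In the same way, the other relation leaves at most $|C_N(f(a_1))|$ choices for $f(t)$.

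For any coset $Ny$, counting commuting pairs gives
$$\sum_{x\in Ny}|C_N(x)|=\sum_{m\in N}\#\{x\in Ny: xm=mx\}\le\sum_{m\in N}|C_N(m)|=|N|\,c(N).$$
Apply this to $f(a_1)$ and to $f(a_g)$. The number of lifts is then at most $|N|^{2g-3}\big(|N|\,c(N)\big)^2$, which is less than $\frac12|N|^{2g}$ by \eqref{eq:classes}.
\end{proof}

We now turn to modules. Let $V$ be a finite-dimensional $\BF_p[\pi_1\Sigma]$-module, and let $I\subset V$ be the span of all vectors $(x-1)v$ with $x\in\pi_1\Sigma$ and $v\in V$. A cocycle $z$ on the free group is determined by its values on the generators, and it descends to $\pi_1\Sigma$ when $z(R)=0$. The cokernel of $z\mapsto z(R)$ is $H^2(\Sigma,V)$, which is isomorphic to $V/I$ by Poincar\'e duality. Hence
\begin{equation}\label{eq:surface}
\dim Z^1(\pi_1\Sigma,V)=2g\dim V-\dim I .
\end{equation}

The surface relation thus imposes $\dim I$ conditions. The point of the next proof is that the second relation makes up the remaining $\dim V-\dim I$.

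\begin{prop}\label{prop:lambda}
If the exponent sum of $b_1$ in $w$ is $\pm1$, then $\prank(\Lambda_w)\le2g$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:nonabelian}, only condition (1) of Proposition \ref{prop:criterion} needs checking. Let $V$ be an $\BF_p[\Lambda_w]$-module of dimension $d$, and put
$$i=\dim I,\qquad j=\dim(1-a_1)V=\dim(1-w)V .$$
Writing $v$ for the value of a cocycle on $t$, we identify $Z^1(\Lambda_w,V)$ with the kernel of
$$\Phi:Z^1(\pi_1\Sigma,V)\oplus V\to V,\qquad\Phi(z,v)=(1-w)v+t\,z(a_1)-z(w).$$

The image of $\Phi$ contains $(1-w)V$, a subspace of $I$ of dimension $j$. Next, let $z_y$ be the cocycle on the free group with $z_y(b_1)=y$ that vanishes on all other generators. We have
$$z_y(R)=a_1(1-b_1a_1^{-1}b_1^{-1})\,y ,$$
so $z_y\in Z^1(\pi_1\Sigma,V)$ for all $y$ in a subspace of dimension $d-j$. For such $y$, the hypothesis on $w$ gives $\Phi(z_y,0)\equiv\pm y$ modulo $I$. Therefore the image of $\Phi$ projects onto a subspace of $V/I$ of dimension at least $d-j-i$.

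Altogether, $\Phi$ has rank at least $j+(d-j-i)=d-i$. By \eqref{eq:surface},
$$\dim Z^1(\Lambda_w,V)\le(2gd-i)+d-(d-i)=2gd .\qedhere$$
\end{proof}

\section{Short graphs in free products}\label{sec:graphs}

We come to lower bounds for rank. The first is known. It extends a theorem of Souto \cite{Souto}, and it is proved by finding a degenerate end in a limit of short subgraphs of minimal length carrier graphs.

\begin{sat}[Biringer {\cite[Theorem 1.1]{Biringer}}]\label{thm:bundles}
Fix $g\ge2$ and $\epsilon>0$. Among the closed orientable hyperbolic 3-manifolds that have injectivity radius at least $\epsilon$ and fiber over the circle with fiber of genus $g$, all but finitely many have fundamental group of rank $2g+1$.
\end{sat}

The second is the following, to which the rest of this section is devoted.

\begin{prop}\label{prop:power}
Let $\Gamma=A_1*\dots*A_n$ be finitely generated and torsion-free, and suppose that $w\in\Gamma$ is not conjugate into any $A_i$. There is an integer $r_0\ge1$ such that for every positive multiple $r$ of $r_0$,
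$$\rank\big(\Gamma/\normal{w^r}\big)=\rank(\Gamma).$$
\end{prop}

After replacing $w$ by a conjugate of a root, we may assume that it is cyclically reduced and not a proper power.

Let $T$ be the Bass--Serre tree whose vertices are the elements $\gamma\in\Gamma$ and the cosets $\gamma A_i$, with an edge joining $\gamma$ to each $\gamma A_i$. Let $o$ be the vertex $1\in\Gamma$. The group $\Gamma$ acts freely on the edges of $T$. We write $|\sigma|$ for the number of edges in a segment $\sigma$.

The element $w$ translates its axis by a distance $\ell$, which is twice its syllable length. We call the translates of this axis \emph{lines}. As $\Gamma$ is torsion-free and $w$ is not a proper power, the stabilizer of a line is generated by a conjugate of $w$. If two lines share $\ell+1$ edges, then suitable generators of their stabilizers agree on an edge and are equal. Consequently,
\begin{equation}\label{eq:overlap}
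\text{distinct lines share at most $\ell$ edges.}
\end{equation}

It follows that the pieces of the relator $w^r$ have length bounded independently of $r$. For any $\lambda>0$, the relator therefore satisfies the small cancellation condition $C'(\lambda)$ once $r$ is large. Greendlinger's lemma for free products \cite[Theorem V.9.3]{LS} then reads:

\begin{fact}\label{fact:greendlinger}
Let $\eta>0$ and let $r$ be sufficiently large. For every nontrivial $x\in\normal{w^r}$, the segment $[o,xo]$ shares at least $(1-\eta)r\ell$ edges with some line.
\end{fact}

For a finitely generated subgroup $H<\Gamma$, let $T_H\subset T$ be the convex hull of the orbit $Ho$. The finite graph $H\backslash T_H$ is the \emph{carrier graph} of $H$, and $\length(H)$ is its number of edges. Call a vertex \emph{marked} if it is the image of $o$, if its vertex group is nontrivial, or if its valence is at least three. All other vertices have valence two, so the marked vertices cut the graph into \emph{arcs}.

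If $\rank(H)\le k$, there are at most $3k$ arcs. To see this, let $b$ be the first Betti number of the graph and let $s$ be the number of marked vertices of the first two kinds. Since $H$ is the free product of the vertex groups and a free group of rank $b$, Grushko's theorem gives $s+b\le k+1$ and $b\le k$. By an Euler characteristic count, there are at most $2s+3b-3\le3k$ arcs.

A long path in a carrier graph must therefore run along a long arc. The next lemma trades that arc for a shorter one. The move goes back to Arzhantseva and Ol'shanskii \cite{AO}, who used it in free groups.

\begin{lem}[Shortening]\label{lem:shorten}
Let $H<\Gamma$ have rank at most $k$, and set $C=3k\ell+2$. Let $L$ be a line with stabilizer $\langle v\rangle$. Let $\sigma=[p,q]\subset L\cap T_H$ be a segment such that no nontrivial element of $H\cap\langle v\rangle$ takes an edge of $\sigma$ to an edge of $\sigma$. If $u\in\Gamma$ satisfies
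$$d(p,uq)<|\sigma|/C-2\ell ,$$
then there is a homomorphism $\theta:H\to\Gamma$ such that
\begin{enumerate}
\item some conjugate of $\theta(H)$ has smaller length than $H$,
\item $\theta(h)h^{-1}\in\normal{u}$ for all $h\in H$,
\item if $h\in H$ and $hp=q$, then $\theta(h)=uh$, and
\item if $u\in\theta(H)$, then $H\subset\theta(H)$.
\end{enumerate}
\end{lem}

\begin{proof}
The edges of $L$ form $\ell$ orbits under $\langle v\rangle$. By hypothesis, and because $\Gamma$ acts freely on edges, two edges of $\sigma$ in the same $\langle v\rangle$-orbit have different images in the carrier graph. So $\sigma$ covers each edge of that graph at most $\ell$ times.

Cut $\sigma$ at the preimages of marked vertices. Every piece, except perhaps the first and the last, covers a whole arc, so there are at most $C$ pieces. Let $\tau_0$ be a longest one. Remove $\ell$ edges from each of its ends and call the result $\tau$. Then
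$$|\tau|\ge|\sigma|/C-2\ell>d(p,uq).$$

We claim that $h\tau$ contains no edge of $\sigma$ when $h\in H$ is nontrivial. Suppose that $h\tau_0$ and $\sigma$ share an edge. They share at most $\ell$ edges, since otherwise \eqref{eq:overlap} would give $h\in\langle v\rangle$, against the hypothesis. The interior vertices of $h\tau_0$ have valence two in $T_H$, so each endpoint of $h\tau_0\cap\sigma$ is an endpoint of $h\tau_0$ or of $\sigma$. As $|\sigma|>\ell$, at least one is an endpoint of $h\tau_0$. The intersection thus lies within $\ell$ edges of an end of $h\tau_0$, which proves the claim.

Delete from $T_H$ the interiors of all the segments $h\tau$. Let $D_-$ and $D_+$ be the components of the remainder that contain the two ends of $\tau$. By the claim, we can label them so that $p\in D_-$ and $q\in D_+$. The components are the vertices of a tree, in which $h\tau$ is an edge from $hD_-$ to $hD_+$. So there is a unique function $c$ from the set of components to $\Gamma$ with
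$$c(D_-)=1,\qquad c(hD_+)=c(hD_-)\,huh^{-1}\quad(h\in H).$$
Define $\theta(h)=c(hD_-)\,h$. For fixed $h$, the functions $D\mapsto c(hD)\,h$ and $D\mapsto\theta(h)\,c(D)$ both satisfy the recursion above, and they agree at $D_-$. Hence
\begin{equation}\label{eq:equivariant}
c(hD)\,h=\theta(h)\,c(D)
\end{equation}
for all $h$ and $D$. Taking $D=h'D_-$ and multiplying on the right by $h'$ shows that $\theta$ is a homomorphism.

Property (2) holds because $c$ takes values in $\normal{u}$. If $hp=q$, then $hD_-=D_+$, which gives (3). For (4), note that
$$c(hD_-)=\theta(h)h^{-1},\qquad c(hD_+)=\theta(h)uh^{-1}.$$
If $u\in\theta(H)$, each of these elements lies in $\theta(H)$ exactly when $h$ does. Start from $c(D_-)=1$ and move through the tree of components, one edge at a time. We find that every $h\in H$ lies in $\theta(H)$.

It remains to prove (1). Consider the subgraph
$$Z=\bigcup_D c(D)D\ \cup\ \bigcup_{h\in H}\theta(h)[p,uq]$$
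of $T$. By \eqref{eq:equivariant} it is invariant under $\theta(H)$. It is connected, because $\theta(h)[p,uq]$ joins $c(hD_-)hD_-$ to $c(hD_+)hD_+$. The number of $\theta(H)$-orbits of edges in $Z$ is at most
$$\length(H)-|\tau|+d(p,uq)<\length(H).$$
Finally, $o$ lies in some component $D$, so $Z$ contains $\gamma o$ for $\gamma=c(D)$. The convex hull of the orbit of $o$ under $\gamma^{-1}\theta(H)\gamma$ lies in $\gamma^{-1}Z$, and (1) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:power}]
Set $k=\rank(\Gamma)-1$, $C=3k\ell+2$ and $\eta=1/(8C)$. Let $r_0$ be a multiple of $(3C)!$ so large that $r_0>8C$ and that Fact \ref{fact:greendlinger} holds for all $r\ge r_0$. Let $r$ be a positive multiple of $r_0$, and note that $\eta r\ell\ge2$.

Suppose that $\Gamma_r=\Gamma/\normal{w^r}$ is generated by $k$ elements. Among the subgroups of $\Gamma$ that have rank at most $k$ and surject onto $\Gamma_r$, choose one, $H$, of least length. This family of subgroups is closed under conjugation.

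Since $H\ne\Gamma$, some factor $A_i$ contains an element $\gamma\notin H$. Choose $h\in H$ with the same image as $\gamma$ in $\Gamma_r$, and with $d(o,ho)$ as small as possible. Apply Fact \ref{fact:greendlinger} to $\gamma^{-1}h$ and translate by $\gamma$. Since $d(o,\gamma o)=2$, we obtain a line $L$ and a segment
$$\sigma=[p,q]\subset L\cap[o,ho],\qquad(1-2\eta)r\ell\le|\sigma|\le r\ell ,$$
with $p$ closer to $o$ than $q$. Let $v$ be the generator of the stabilizer of $L$ that translates from $p$ towards $q$. Write $H\cap\langle v\rangle=\langle v^j\rangle$ with $j\ge0$. There are three cases.

\smallskip
\noindent\emph{Case 1: $1\le j\le3C$.} Then $j$ divides $r$. So $v^{-r}h$ lies in $H$, and it has the same image as $h$ in $\Gamma_r$. But
$$d(o,v^{-r}ho)=d(v^ro,ho)\le d(o,p)+(r\ell-|\sigma|)+d(q,ho)<d(o,ho),$$
contrary to the choice of $h$.

\smallskip
\noindent\emph{Case 2: $j=0$.} Put $u=v^{-r}$. Since $r>4C$ and $|\sigma|\ge\frac34r\ell$, we have
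$$d(p,uq)=r\ell-|\sigma|\le\frac{r\ell}{4C}<\frac{|\sigma|}{C}-2\ell .$$
So Lemma \ref{lem:shorten} applies. The group $\theta(H)$ has rank at most $k$, and by (2) it surjects onto $\Gamma_r$. Now (1) contradicts the choice of $H$.

\smallskip
\noindent\emph{Case 3: $j>3C$.} Here $L$ is the axis of $v^j\in H$, so $L\subset T_H$. Apply Lemma \ref{lem:shorten} to the segment $[p,v^jp]$ and to $u=v^{1-j}$. This is allowed, as $d(p,uv^jp)=\ell<j\ell/C-2\ell$. By (3) we have $\theta(v^j)=v$, so $u\in\theta(H)$. By (4), $\theta(H)$ contains $H$ and therefore surjects onto $\Gamma_r$. Once more, (1) contradicts the choice of $H$.
\end{proof}

\section{Hyperbolic manifolds with a large gap}\label{sec:main}

Our examples are assembled from copies of a single block.

\begin{prop}\label{prop:block}
There is a closed orientable hyperbolic 3-manifold $B$, divided by a connected surface of genus $3$ into two pieces $Y$ and $U$, such that
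\begin{enumerate}
\item $\rank(\pi_1B)=5$ and $\prank(\pi_1Y)\le4$,
\item $U$ is a handlebody and $\pi_1U\to\pi_1B$ is injective,
\item $Y$ is obtained by attaching 2-handles to a handlebody of genus $5$,
\item $Y$ is irreducible, $\D Y$ is incompressible in $Y$, and $\pi_1Y$ contains no $\BZ^2$.
\end{enumerate}
\end{prop}

We first show how this implies the main theorem. By a \emph{meridian} of a 3-manifold we mean an essential simple closed curve on its boundary that bounds a disk in the manifold. Distances between curves are measured in the curve graph.

\begin{named}{Theorem \ref{thm:main}}
For every $n\ge1$ there is a closed orientable hyperbolic 3-manifold $M$ with $\rank(\pi_1M)=5n$ and $\prank(\pi_1M)\le4n$.
\end{named}

\begin{proof}
Attaching a handlebody along its whole boundary adds no generators, so $\pi_1B$ is a quotient of $\pi_1Y$. For $n=1$ we can therefore take $M=B$. Assume that $n\ge2$.

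Let $M_0$ be the connected sum of $n$ copies of $B$, formed along balls that meet $\D Y$ in disks. Then
$$M_0=X\cup_FW,$$
where $X$ is a boundary connected sum of $n$ copies of $Y$, the handlebody $W$ is a boundary connected sum of $n$ copies of $U$, and $F$ is their common boundary. The group $\Gamma=\pi_1M_0$ is the free product of $n$ copies of $\pi_1B$. It is torsion-free, and has rank $5n$ by Grushko's theorem. A finite quotient of $\pi_1X$ is generated by the images of $n$ copies of $\pi_1Y$, so
\begin{equation}\label{eq:X}
\prank(\pi_1X)\le4n .
\end{equation}

Every meridian of $X$ is a meridian of $W$. Indeed, the maps from $\pi_1F$ to $\pi_1X$ and to $\pi_1W$ both factor through the free product of $n$ copies of $\pi_1\D Y$. This free product injects into $\pi_1X$ by (4). So a meridian of $X$ is null-homotopic in $W$, and Dehn's lemma applies.

Hempel \cite{Hempel} showed that in every genus at least two there are Heegaard splittings of arbitrarily large distance. In particular, there is an essential simple closed curve $K\subset F$ at distance at least $3$ from every meridian of $W$. By Lemma \ref{lem:hyperbolic} in the appendix, the exterior $E$ of $K$ in $M_0$ is hyperbolic.

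Let $w\in\Gamma$ be represented by $K$. A simple closed curve on the boundary of a handlebody that meets every meridian is not conjugate into a proper free factor of its fundamental group \cite{Stallings}. So in the free product $\pi_1W=\pi_1U*\dots*\pi_1U$, the curve $K$ is represented by a cyclically reduced word with at least two syllables. By (2), this word stays cyclically reduced in $\Gamma$. Hence $w$ is not conjugate into a factor of $\Gamma$.

On $\D E$, let $\mu$ be the slope that bounds a disk in the neighborhood of $K$, and let $\lambda$ be the slope determined by $F$. Let $M_r$ be the Dehn filling of $E$ along $\mu\lambda^r$. By Thurston's Dehn filling theorem, $M_r$ is hyperbolic for all large $r$. Fix such an $r$ that is a multiple of the integer $r_0$ from Proposition \ref{prop:power}, and set $M=M_r$.

The surjection $\pi_1E\to\Gamma$ kills $\mu$ and sends $\lambda$ to a conjugate of $w$. It therefore induces a surjection $\pi_1M\to\Gamma/\normal{w^r}$, and Proposition \ref{prop:power} gives
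$$\rank(\pi_1M)\ge5n .$$
On the other hand, $M$ can also be obtained by cutting $M_0$ along $F$ and regluing by a power of the Dehn twist about $K$. So $M$ is the union of $X$ and a handlebody, and $\pi_1M$ is a quotient of $\pi_1X$. By \eqref{eq:X}, we have $\prank(\pi_1M)\le4n$. By (3), the Heegaard genus of $M$ is at most $5n$, so the rank and the genus both equal $5n$.
\end{proof}

We still have to construct the block.

\begin{proof}[Proof of Proposition \ref{prop:block}]
Let $\Sigma$ have genus two. Every symplectic automorphism of $H_1(\Sigma;\BZ)$ is induced by a pseudo-Anosov map \cite{Papadopoulos}. Choose a pseudo-Anosov $\psi$ that acts on homology by $a_i\mapsto b_i$, $b_i\mapsto-a_i$. This action has order four, so every power $\psi^{4m+1}$ acts in the same way.

The mapping tori of these powers are hyperbolic \cite{Thurston}. They are pairwise distinct covers of one closed manifold, so their injectivity radii are bounded below. By Theorem \ref{thm:bundles}, one of them has fundamental group of rank $5$. Call it $B$, and let $\varphi$ be its monodromy.

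Let $A\subset\Sigma$ be an open annulus around the curve $a_1$. In a product neighborhood $\Sigma\times[-1,1]$ of a fiber, put
$$U=(\Sigma\setminus A)\times[-1,1],$$
and let $Y$ be the closure of $B\setminus U$. Then $U$ is a handlebody of genus $3$. Its fundamental group injects into that of the fiber, which gives (2).

The manifold $Y$ consists of a product $\Sigma\times I$ and a thickened annulus joining the curve $a_1$ on one boundary component to $\varphi^{\pm1}(a_1)$ on the other. The product is a handlebody of genus $4$ with one 2-handle, and the thickened annulus contributes a 1-handle and a 2-handle. This proves (3). It also shows that $\pi_1Y=\Lambda_w$, where $w$ represents a simple closed curve homologous to $\pm b_1$. So (1) follows from Proposition \ref{prop:lambda}.

As $Y$ is obtained from irreducible pieces by gluing along incompressible annuli, it is irreducible. Suppose that $\Lambda_w$ acts on a tree with trivial edge stabilizers. The subgroups $\pi_1\Sigma$ and $t(\pi_1\Sigma)t^{-1}$ each fix a unique vertex. They share the nontrivial element $w$, so these vertices coincide, and $t$ fixes the same vertex. Thus $\Lambda_w$ is not a free product, and $\D Y$ is incompressible.

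Finally, $\langle a_1\rangle$ and $\langle w\rangle$ are nonconjugate maximal cyclic subgroups of $\pi_1\Sigma$. Hence no nontrivial element of $\Lambda_w$ fixes two edges of the Bass--Serre tree of the HNN extension. A subgroup isomorphic to $\BZ^2$ would then have to fix a vertex, which is impossible since $\pi_1\Sigma$ has no such subgroup.
\end{proof}

\section{Corollaries for fibered manifolds}\label{sec:fibered}

For a mapping torus the fiber group is normal, and this simplifies the count of cocycles.

\begin{sat}\label{thm:scalar}
Let $M$ be the mapping torus of an orientation-preserving homeomorphism $\varphi$ of a closed orientable surface $\Sigma$ of genus $g\ge2$. Then $\prank(\pi_1M)=2g+1$ if $\varphi$ acts on $H_1(\Sigma;\BF_p)$ as a scalar for some prime $p$. Otherwise, $\prank(\pi_1M)\le2g$.
\end{sat}

\begin{proof}
Write $G=\pi_1M=\pi_1\Sigma\rtimes\langle t\rangle$. Assume first that $\varphi$ is not a scalar modulo any prime. By Lemma \ref{lem:nonabelian}, it suffices to verify condition (1) of Proposition \ref{prop:criterion} with $k=2g$. Let $V$ be a finite simple $G$-module, of characteristic $p$.

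Suppose that $\pi_1\Sigma$ acts nontrivially. Its space of fixed vectors and the subspace $I$ are submodules, so the first is zero and $I=V$. A cocycle that vanishes on $\pi_1\Sigma$ sends $t$ to a fixed vector, and so is zero. By \eqref{eq:surface}, we get $|Z^1(G,V)|\le|V|^{2g-1}$.

Suppose that $\pi_1\Sigma$ acts trivially. Then $V$ is a finite field, on which $t$ acts by a scalar $\alpha$. The restriction of a cocycle to $\pi_1\Sigma$ lies in the $\alpha$-eigenspace of the monodromy on $H^1(\Sigma;V)\cong V^{2g}$. This is a proper subspace, since $\varphi$ is not a scalar modulo $p$. The value on $t$ contributes one more dimension, so $|Z^1(G,V)|\le|V|^{2g}$.

Assume now that $\varphi$ is a scalar modulo $p$. Then $G$ surjects onto $Q=\BF_p^{2g}\rtimes\BZ/p(p-1)$, where the cyclic group acts by scalars. After Nielsen moves, all but one member of any generating tuple of $Q$ lie in $\BF_p^{2g}$. Their span is a normal subgroup with cyclic quotient, and this forces it to be all of $\BF_p^{2g}$. So $\rank(Q)=2g+1$.
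\end{proof}

\begin{named}{Theorem \ref{thm:covers}}
Every closed hyperbolic 3-manifold has infinitely many finite covers $M$ with $\prank(\pi_1M)<\rank(\pi_1M)$.
\end{named}

\begin{proof}
By Agol \cite{Agol}, the manifold has an orientable finite cover that fibers over the circle, and whose fundamental group $G$ admits a surjection $\rho$ onto a nonabelian free group $\Phi$. Let $\chi:G\to\BZ$ be the surjection given by the fibration, and let $S$ be its kernel.

The subgroup $\rho(S)$ is finitely generated and normal in $\Phi$. It is nontrivial because $\Phi$ is not cyclic, so it has finite index. After replacing $G$ by $\rho^{-1}(\rho(S))$, we may assume that $\rho(S)=\Phi$. Then $(\rho,\chi):G\to\Phi\times\BZ$ is onto.

Choose a basis $x,y,\dots$ of $\Phi$. Let $\Phi'$ be the subgroup of index two consisting of the elements with even exponent sum in $x$. It has a basis containing $y$ and $xyx^{-1}$. So for no prime $p$ does conjugation by $x$ act on $H_1(\Phi';\BF_p)$ as a scalar.

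For $n\ge1$, let $G_n<G$ be the preimage of the subgroup generated by $\Phi'\times\{0\}$ and $(x,n)$. It has index $2n$. The corresponding cover $M_n$ fibers over the circle with fiber group $S'=S\cap\rho^{-1}(\Phi')$. The genus $g$ of the fiber does not depend on $n$. The surjection $\rho:S'\to\Phi'$ carries the monodromy to conjugation by $x$, so the monodromy is not a scalar modulo any prime. By Theorem \ref{thm:scalar}, we have $\prank(G_n)\le2g$ for all $n$.

The manifolds $M_n$ are pairwise distinct, and their injectivity radii are bounded below. By Theorem \ref{thm:bundles}, we have $\rank(G_n)=2g+1$ for all large $n$.
\end{proof}

\section{Appendix}

Here we verify that the knot used in the proof of Theorem \ref{thm:main} is hyperbolic. The argument is of a standard kind; compare \cite{Hempel}.

\begin{lem}\label{lem:hyperbolic}
Let $M_0=X\cup_FW$ be a closed orientable 3-manifold with $\rank(\pi_1M_0)\ge3$, where $W$ is a handlebody of genus at least two. Assume that $X$ is irreducible, that $\pi_1X$ contains no $\BZ^2$, and that the meridians of $X$ form a nonempty subset of the meridians of $W$. If an essential simple closed curve $K\subset F$ has distance at least $3$ from every meridian of $W$, then its exterior $E$ in $M_0$ has a complete hyperbolic structure of finite volume on its interior.
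\end{lem}

\begin{proof}
We can view $E$ as the union of $X$ and $W$ along the complement $P\subset F$ of an annulus around $K$. Every meridian of either piece meets $K$, so $P$ is incompressible in both. Hence $E$ is irreducible, and the fundamental groups of $X$ and $W$ inject into $\pi_1E$.

Let $A$ be a properly embedded incompressible annulus in $X$ or $W$ whose boundary is disjoint from $K$. We claim that $A$ is parallel to an annulus in $F$. Suppose not, and choose a compressing disk for $F$ on the same side that meets $A$ minimally. If the intersection is nonempty, then it consists of arcs that are essential in $A$. An outermost one gives a boundary compression of $A$. The result is a disk that can be pushed off $A$, and it is essential because $A$ is not boundary parallel. In either case, some meridian is disjoint from $\D A$. This meridian has distance at most $2$ from $K$, a contradiction.

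Now let $T\subset E$ be an incompressible torus, isotoped to meet $P$ minimally. It does meet $P$, since neither $\pi_1X$ nor $\pi_1W$ contains $\BZ^2$. So $P$ cuts $T$ into incompressible annuli. By the claim, each of them is parallel to an annulus in $F$, and by minimality that annulus contains $K$.

Thus all curves of $T\cap F$ are parallel to $K$, and in both $X$ and $W$ the annuli are nested around $K$. The innermost annulus in $X$ and the innermost annulus in $W$ have the same boundary. Their union is therefore all of $T$, and $T$ is parallel to $\D E$.

By Thurston's hyperbolization theorem \cite{Thurston}, $E$ is either hyperbolic or Seifert fibered. Suppose that it is Seifert fibered. Having one boundary component and no essential torus, it fibers over a disk with at most two cone points or over a M\"obius band with none. In each case $\pi_1E$ is generated by two elements. This is impossible, because $\pi_1E$ surjects onto $\pi_1M_0$.
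\end{proof}

\end{document}
```
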